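\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm1}{Theorem}
\newtheorem{cor1}[thm1]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\sA{\mathsf{A}}
\def\sB{\mathsf{B}}
\def\sH{\mathsf{H}}
\DeclareMathOperator\proj{proj}
\DeclareMathOperator\Aut{Aut}

\title{BN-pairs with non-crystallographic Weyl groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tits showed that a finite Coxeter group is the Weyl group of a BN-pair precisely when its diagram has no subdiagram of type~$\sH_3$. We study the corresponding problem for infinite Coxeter groups. We prove that if a diagram has no subdiagram of type $\sA_3$, $\sB_3$ or $\sH_3$, then buildings of that type can be amalgamated over arbitrary subbuildings, and each of them embeds in a thick building with a strongly transitive automorphism group. This solves the problem in rank~$3$, and for even, large type and two-dimensional Coxeter systems of every rank. We also construct, for every $n\geq 3$, a non-Moufang generalised $n$-gon with a saturated BN-pair in which $B=U\rtimes H$. Thus nilpotency of~$U$ cannot be omitted from the classification of split BN-pairs of rank~$2$.
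\end{abstract}

\section*{Introduction}

Let $(W,S)$ be a Coxeter system of finite rank with Coxeter matrix $(m_{st})$. We say that $(W,S)$ is a \textit{Weyl system} if some group has a BN-pair of type $(W,S)$, or equivalently if some thick building of type $(W,S)$ admits a strongly transitive group. It is a basic problem to determine which Coxeter systems are Weyl systems.

Tits~\cite{Tit:77} solved this problem for finite~$W$. He showed that there is no thick building of type~$\sH_3$, and that free constructions give BN-pairs of all dihedral types. For infinite $W$ a subdiagram of type $\sH_3$ is still an obstruction, since residues of thick buildings are thick. In the other direction, Moody and Teo~\cite{MT:72} proved that $(W,S)$ is a Weyl system if it is \textit{crystallographic}, meaning that $m_{st}\in\{2,3,4,6,\infty\}$ for all $s\neq t$. Twisted Kac--Moody groups provide further examples involving the label~$8$, see~\cite{Hee:90}.

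The constructions of Ronan~\cite{Ron:86} and Ronan and Tits~\cite{RT:87} give thick buildings with other labels, but they proceed outwards from a base chamber and do not by themselves supply transitive groups. Amalgamation methods have produced very homogeneous generalised polygons and twin trees (Tent~\cite{Ten:00,Ten:11}), non-discrete affine buildings with dihedral spherical Weyl group (Berenstein and Kapovich~\cite{BK:12}), and geometries of Coxeter type (Struyve~\cite{Str:15}). However, to our knowledge it was not known whether, for example, the triangle groups $(2,3,7)$ and $(5,5,5)$ are Weyl groups of BN-pairs.

Call $(W,S)$ \textit{flexible} if its diagram has no subdiagram of type $\sA_3$, $\sB_3$ or $\sH_3$. In other words, every spherical subset of $S$ of size~$3$ is reducible. Every label can occur in a flexible system, and spherical subsets can be arbitrarily large. Our main result is the following.

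\begin{thm1}\label{thm:main}
Let $(W,S)$ be flexible.
\begin{enumerate}
\item[$(a)$] Let $\Delta_1$ and $\Delta_2$ be buildings of type $(W,S)$ with a common subbuilding $\Delta_0$. There is a thick building $\Xi$ of type $(W,S)$ with embeddings $\Delta_1\to\Xi$ and $\Delta_2\to\Xi$ which agree on~$\Delta_0$.
\item[$(b)$] Every building of type $(W,S)$ embeds in a thick building $\Delta^*$ in which each isomorphism between countable subbuildings extends to an automorphism. In particular, $\Aut(\Delta^*)$ is strongly transitive with respect to the complete system of apartments.
\item[$(c)$] There is a countable group with a BN-pair of type $(W,S)$.
\end{enumerate}
\end{thm1}

For several large classes of Coxeter systems this decides the problem completely.

\begin{cor1}\label{cor:main}
Let $(W,S)$ be a Coxeter system of finite rank.
\begin{enumerate}
\item[$(a)$] If $|S|\leq 3$, then $(W,S)$ is a Weyl system if and only if it is not of type~$\sH_3$.
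\item[$(b)$] If no $m_{st}$ equals $3$, or no $m_{st}$ equals $2$, or no three elements of $S$ generate a finite group, then $(W,S)$ is a Weyl system.
\item[$(c)$] If $(W,S)$ is irreducible and each proper connected subdiagram is spherical or affine, then $(W,S)$ is a Weyl system if and only if it has no subdiagram of type~$\sH_3$.
\end{enumerate}
\end{cor1}

Part (b) includes the even Coxeter groups and the reflection groups of all hyperbolic Coxeter polygons. Part (c) includes the hyperbolic simplex groups of finite covolume. We do not settle the problem in full generality: our results say nothing about connected diagrams without $\sH_3$ which have both a non-crystallographic label and a subdiagram of type $\sA_3$ or~$\sB_3$ (see Remark~\ref{rem:limit}).

Our second theorem concerns rank~$2$. Let $G$ be a strongly transitive group of automorphisms of a thick generalised $n$-gon, with $n\geq 3$. Let $B$ be the stabiliser of a chamber, and let $H$ be the pointwise stabiliser of an apartment containing it. If $B=UH$ for a \textit{nilpotent} normal subgroup $U$ of $B$, then the polygon is Moufang, and so $n\in\{3,4,6,8\}$ by~\cite{TW:02}. This is due to Fong and Seitz~\cite{FS:73} for finite groups, and to Tent and Van Maldeghem~\cite{TVM:03} and Tent~\cite{Ten:04} in general. We show that a splitting alone has neither consequence.

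\begin{thm1}\label{thm:split}
Let $n\geq 3$. Every countable thick generalised $n$-gon embeds in a thick generalised $n$-gon $\Gamma$ with a countable torsion-free strongly transitive group $G\leq\Aut(\Gamma)$ for which $B=U\rtimes H$. The normal subgroup $U$ of $B$ acts regularly on the chambers opposite the chamber fixed by~$B$. In particular there are such examples with $\Gamma$ not Moufang, for every $n\geq 3$.
\end{thm1}

Let us indicate the idea behind Theorem~\ref{thm:main}. The blueprint theorem of Ronan and Tits constructs buildings in which all rank~$2$ residues of a given type are copies of one labelled polygon. The buildings that we wish to amalgamate have no such uniformity. We therefore label each step of a gallery by its class under the parallelism coming from commuting generators. These labels record so much about the position of a residue that all residues of a given type fit without conflict into a single labelled polygon.

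Section~\ref{sec:1} fixes notation and recalls the blueprint theorem. Theorem~\ref{thm:main}(a) is proved in Section~\ref{sec:2}, and the remaining parts and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:3}. Section~\ref{sec:4} contains the proof of Theorem~\ref{thm:split}.

\section{Definitions and background}\label{sec:1}

The standard facts used below can be found in \cite[Chapters 5 and 6]{AB:08}. A building of type $(W,S)$ is regarded as a set $\Delta$ of chambers with a Weyl distance $\delta:\Delta\times\Delta\to W$. Every panel has at least two chambers, and $\Delta$ is \textit{thick} if every panel has at least three. An \textit{embedding} is a map preserving $\delta$, and a \textit{subbuilding} is a subset which is a building of type $(W,S)$ under the restriction of~$\delta$. Thus apartments are subbuildings, and automorphisms preserve types. The union of a chain of buildings is a building.

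The distance $\delta(x,y)$ is the product of the letters in the type of any gallery of reduced type from $x$ to~$y$. This gives the following criterion.

\begin{lemma}\label{lem:local}
A map between buildings of type $(W,S)$ is an embedding if, for each $s\in S$, it sends distinct $s$-adjacent chambers to distinct $s$-adjacent chambers.
\end{lemma}

If $R$ is a residue and $z$ is a chamber, then $\proj_R(z)$ denotes the chamber of $R$ nearest to~$z$. For all $y\in R$ we have
\begin{align}\label{eq:gate}
\delta(z,y)=\delta(z,\proj_R(z))\,\delta(\proj_R(z),y),\quad\text{with lengths adding}.
\end{align}
Suppose that a subbuilding $\Delta_0$ meets $R$. Then $R\cap\Delta_0$ is a residue of $\Delta_0$ of the same type. Moreover $\proj_R(z)\in\Delta_0$ for each $z\in\Delta_0$, because the sets $\delta(z,R)$ and $\delta(z,R\cap\Delta_0)$ are the same coset in~$W$.

Now fix a base chamber~$c$. The \textit{gate} of a residue $R$ is $\proj_R(c)$. An \textit{$s$-step} is a pair $(x,y)$ of distinct chambers in an $s$-panel with gate~$x$. A gallery of reduced type starting at $c$ consists of steps.

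If $I,J\subseteq S$ are disjoint and commute elementwise, then a residue of type $I\cup J$ is a direct product $R\times R'$ of buildings of types $I$ and~$J$. By~(\ref{eq:gate}), for $y,y'\in R'$ the isomorphism
\begin{align}\label{eq:parallel}
R\times\{y\}\to R\times\{y'\},\qquad (x,y)\mapsto(x,y'),
\end{align}
sends the gate of each residue contained in $R\times\{y\}$ to the gate of its image.

\begin{defn}
Let $(A_s)_{s\in S}$ be nonempty sets. A \textit{labelling} of a building with a base chamber assigns an element of $A_s$ to each $s$-step, in such a way that the steps in each $s$-panel correspond bijectively to~$A_s$. A \textit{blueprint} consists of a labelled building $\Pi_{st}$ of type $\{s,t\}$, with a base chamber, for each two-element subset $\{s,t\}$ of~$S$. A labelled building \textit{conforms} to the blueprint if each residue of type $\{s,t\}$, based at its gate, is isomorphic to $\Pi_{st}$ as a labelled building. The blueprint is \textit{realisable} if some building conforms to it.
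\end{defn}

\begin{thm}[{Ronan and Tits \cite{RT:87}; see also \cite[Chapter~7]{Ron:89}}]\label{thm:RT}
A blueprint is realisable if its restriction to each spherical subset of $S$ of size $3$ is realisable.
\end{thm}

A building of type $\{s,t\}$ with $m=m_{st}<\infty$ is the same thing as a \textit{generalised $m$-gon}, that is, a bipartite graph of diameter $m$ and girth $2m$ with all valencies at least~$2$. The chambers are the edges, and the panels are the vertices. Call a bipartite graph \textit{$m$-sparse} if it has no cycle of length less than~$2m$. Two vertices are \textit{$m$-distant} if their types are those of the ends of a path of length $m-1$, but their distance is greater than $m-1$. Their distance is then at least $m+1$, and possibly infinite. Parts (b) and (c) of the next lemma describe the free completion of~\cite{Tit:77}.

\begin{lemma}\label{lem:graphs}
Let $m\geq 3$.
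\begin{enumerate}
\item[$(a)$] The union of two $m$-sparse graphs which intersect in a generalised $m$-gon is $m$-sparse.
\item[$(b)$] Given a set of pairs of $m$-distant vertices in an $m$-sparse graph, join each pair by a new path of length $m-1$. The resulting graph is $m$-sparse.
\item[$(c)$] Let $\kappa$ be an infinite cardinal. A nonempty $m$-sparse graph with at most $\kappa$ vertices is a subgraph of a generalised $m$-gon in which every vertex has valency~$\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $P$ be the intersection. A cycle lying in neither graph contains two edge-disjoint paths, one in each graph, which have their ends in $P$ and use no edge of~$P$. The ends of such a path are joined in $P$ by a path of length at most~$m$. Hence each of the two paths has length at least~$m$.

(b) A cycle containing exactly one new path has length at least $(m-1)+(m+1)$. A cycle containing exactly two new paths also contains an old edge, because the two paths join different pairs. Its length is therefore at least $2m-1$, and it is even. Any other new cycle has length at least $3(m-1)\geq 2m$.

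(c) Alternately attach $\kappa$ pendant edges to every vertex, and apply (b) to all $m$-distant pairs. The union of the resulting sequence of graphs has the required properties.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(a)}\label{sec:2}

In this section $(W,S)$ is flexible. We may assume that $\Delta_1\cap\Delta_2=\Delta_0$, and we write $X=\Delta_1\cup\Delta_2$. Fix a base chamber $c\in\Delta_0$.

\subsection{Residues and labels in $X$}

Let $I\subseteq S$ and $x,y\in X$. If $x$ and $y$ lie in a common $\Delta_i$, write $x\equiv_I y$ when $\delta(x,y)\in W_I$. Otherwise, write $x\equiv_I y$ when there is $z\in\Delta_0$ with $\delta(x,z),\delta(z,y)\in W_I$. Since a residue of $\Delta_i$ meets $\Delta_0$ in at most one residue, this is an equivalence relation. We call its classes the \textit{$I$-classes}. An $I$-class is either a residue of some $\Delta_i$ which misses $\Delta_0$, or else the union of the residues of $\Delta_1$ and $\Delta_2$ containing a given $I$-residue of~$\Delta_0$. In the second case these three residues have the same gate. Thus gates and steps are well defined in~$X$.

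\begin{lemma}\label{lem:intersection}
If $x\equiv_I y$ and $x\equiv_J y$, then $x\equiv_{I\cap J}y$.
\end{lemma}

\begin{proof}
If $x$ and $y$ lie in a common $\Delta_i$, this follows from $W_I\cap W_J=W_{I\cap J}$. So let $x\in\Delta_1\setminus\Delta_0$ and $y\in\Delta_2\setminus\Delta_0$. The residues $R_I$ and $R_J$ of $\Delta_1$ of types $I$ and $J$ containing $x$ both meet~$\Delta_0$. Choose $z\in R_I\cap\Delta_0$ and put $x_0=\proj_{R_J}(z)$. Then $x_0\in R_J\cap\Delta_0$. Also $x_0$ lies on a minimal gallery from $z$ to $x$, and hence $x_0\in R_I$. Thus $x\equiv_{I\cap J}x_0$. In the same way $y\equiv_{I\cap J}y_0$ for some $y_0\in\Delta_0$. Now $x_0\equiv_I y_0$ and $x_0\equiv_J y_0$, and the first case applies to $x_0$ and~$y_0$.
\end{proof}

For $s\in S$ let $s^{\perp}=\{r\in S\mid m_{rs}=2\}$, so that $s\notin s^{\perp}$. Let $\lambda_s(y)$ denote the $s^{\perp}$-class of $y\in X$. We define the \textit{label} of an $s$-step $(x,y)$ of $X$ to be $\lambda_s(y)$.

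\begin{lemma}\label{lem:labels}
Let $(x,y)$ and $(x',y')$ be $s$-steps of $X$ with the same label. Then $x\equiv_{s^{\perp}}x'$. If moreover $x=x'$, then $y=y'$.
\end{lemma}

\begin{proof}
The chambers $y$ and $y'$ are joined by a sequence in which consecutive terms are $r$-adjacent in some $\Delta_i$, for various $r\in s^{\perp}$. By~(\ref{eq:parallel}), the gates of the $s$-panels of two such terms are again $r$-adjacent. This proves the first statement. If $x=x'$, then $y\equiv_{\{s\}}y'$ and $y\equiv_{s^{\perp}}y'$, and so $y=y'$ by Lemma~\ref{lem:intersection}.
\end{proof}

Choose an infinite cardinal $\kappa>|X|$. For each $s\in S$ choose a set $A_s$ of cardinality $\kappa$ which contains all $s^{\perp}$-classes of $X$ as elements.

\subsection{One polygon for all residues}

The following proposition is the main step of the proof.

\begin{prop}\label{prop:blueprint}
There is a blueprint $(\Pi_{st})$ with label sets $(A_s)$ having the following properties.
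\begin{enumerate}
\item[$(a)$] Each residue of type $\{s,t\}$ in $\Delta_1$ or $\Delta_2$ has a label-preserving embedding in $\Pi_{st}$ which sends its gate to the base chamber.
\item[$(b)$] The blueprint is realisable.
\end{enumerate}
\end{prop}

\begin{proof}
Let $m=m_{st}$. Let $L_s=A_s\sqcup\{*\}$ be the building of type $\{s\}$ based at $*$ in which the step $(*,a)$ has label~$a$.
\smallskip

\noindent\textit{Case 1: $m=2$.} Let $\Pi_{st}=L_s\times L_t$, where each step is labelled as in the factor in which it takes place. Let $R$ be a residue of type $\{s,t\}$ in $\Delta_i$. It is the product of the two panels through its gate. The map $\lambda_s$ is constant on $t$-panels and $\lambda_t$ is constant on $s$-panels. So the required embedding is the product of the embeddings of these two panels in $L_s$ and $L_t$ given by Lemma~\ref{lem:labels}.
\smallskip

\noindent\textit{Case 2: $m=\infty$.} Let $\Pi_{st}$ be the tree of valency $\kappa$, with any base edge and any labelling. A residue of type $\{s,t\}$ is a tree, and distinct steps at one of its vertices have distinct labels. It is embedded by working outwards from its gate.
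\smallskip

\noindent\textit{Case 3: $3\leq m<\infty$.} Put $J=s^{\perp}\cap t^{\perp}$. In each $(\{s,t\}\cup J)$-class $Q$ of $X$ choose one $\{s,t\}$-class $R_Q$, taking $R_Q$ to meet $\Delta_0$ whenever $Q$ does. Let $g_Q$ be the gate of~$R_Q$.

Let $R$ be a residue of type $\{s,t\}$ in $\Delta_i$, contained in the class~$Q$. By our choice $R_Q\cap\Delta_i$ is nonempty, and it is a residue of type $\{s,t\}$ inside the residue $Q\cap\Delta_i$. The isomorphism $R\to R_Q\cap\Delta_i$ in~(\ref{eq:parallel}) preserves gates. It moves each chamber within its $J$-class, and so it also preserves labels. It is therefore enough to place all of the $R_Q$ in a single labelled polygon.

Regard $R_Q$ as a graph whose edges are its chambers and whose vertices are its $\{s\}$-classes and $\{t\}$-classes. It is either a generalised $m$-gon, or a union of two generalised $m$-gons intersecting in a third. So it is $m$-sparse by Lemma~\ref{lem:graphs}(a).

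Let $T$ be the following tree. It has a central edge $e$, with ends $v_s$ and $v_t$ of types $s$ and~$t$. For each $r\in\{s,t\}$ and each $r^{\perp}$-class $a$ of $X$ it has a pendant edge $e_{r,a}$ at~$v_r$. Let $T_Q\subseteq R_Q$ be the tree formed by $g_Q$ and the edges meeting it. By Lemma~\ref{lem:labels} there is an embedding $T_Q\to T$ which sends $g_Q$ to $e$, and sends $x$ to $e_{r,\lambda_r(x)}$ whenever $(g_Q,x)$ is an $r$-step. Let $P$ be the graph obtained by gluing every $R_Q$ to $T$ along this embedding.
\smallskip

\noindent\textit{Claim 1:} The graph $P$ is $m$-sparse.
\smallskip

\noindent\textit{Proof of Claim 1:} Consider a cycle which is not contained in any one~$R_Q$. Cutting it at the vertices of $T$ decomposes it into edges of $T$ and \textit{arcs}. Here an arc is a path in some $R_Q$ which has distinct ends in $T_Q$ and is otherwise disjoint from~$T$. There is at least one arc, as $T$ is a tree. If there were only one, lying in $R_Q$ say, then the rest of the cycle would be the unique path in $T$ between its ends. This path lies in $T_Q$, contrary to our assumption. So there are at least two arcs. Since $T_Q$ has diameter at most $3$, each arc has length at least $2m-3$. Thus the cycle has length at least $4m-6\geq 2m$.
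\smallskip

Each vertex $v$ of $R_Q$ has a gate edge, and each of the other edges at $v$ carries the label of the step from the gate edge to it. If $v$ lies in $T$, then its gate edge is $e$ when $v\in\{v_s,v_t\}$, and is the unique edge of $T$ at $v$ when $v$ is a leaf. So the gate edge at a vertex of $P$ does not depend on~$Q$. Similarly, the label of $e_{r,a}$ at $v_r$ is $a$ in every $R_Q$ containing this edge.
\smallskip

\noindent\textit{Claim 2:} Distinct labelled edges at a vertex $v$ of $P$ have distinct labels at~$v$.
\smallskip

\noindent\textit{Proof of Claim 2:} This is clear for $v_s$ and $v_t$. A vertex outside $T$ belongs to only one $R_Q$, and there the claim follows from Lemma~\ref{lem:labels}. By symmetry it remains to consider the leaf $v$ of an edge $e_{s,a}$, which is a vertex of type~$t$.

Two labelled edges at $v$ come from $t$-steps $(x,y)$ in $R_Q$ and $(x',y')$ in $R_{Q'}$, for some $Q$ and $Q'$, where $\lambda_s(x)=\lambda_s(x')=a$. Suppose that these steps have the same label. Then $x\equiv_{t^{\perp}}x'$ by Lemma~\ref{lem:labels}. Since also $x\equiv_{s^{\perp}}x'$, Lemma~\ref{lem:intersection} gives $x\equiv_J x'$. Hence $Q=Q'$, and so $x\equiv_{\{s,t\}}x'$. Because $J\cap\{s,t\}=\emptyset$, another application of Lemma~\ref{lem:intersection} gives $x=x'$. Finally $y=y'$ by Lemma~\ref{lem:labels}, and the claim follows.
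\smallskip

By Claim~1 and Lemma~\ref{lem:graphs}(c), the graph $P$ lies in a generalised $m$-gon $\Pi_{st}$ of valency~$\kappa$. Take $e$ as its base chamber. By Lemma~\ref{lem:local} each nonempty $R_Q\cap\Delta_i$ is a subbuilding of $\Pi_{st}$, and so the gate edges above are also the gates in~$\Pi_{st}$. In each panel of $\Pi_{st}$ the steps which already carry labels carry distinct labels, by Claim~2. There are at most $|X|<\kappa$ such labels. Hence the partial labelling extends, one panel at a time, to a labelling of $\Pi_{st}$ by $A_s$ and~$A_t$. This completes Case~3 and proves~(a).
\smallskip

To prove (b), consider a spherical subset of $S$ of size~$3$. Since $(W,S)$ is flexible, it has the form $\{r,s,t\}$ with $m_{rs}=m_{rt}=2$. By the choice made in Case~1, the building $L_r\times\Pi_{st}$ with the product labelling conforms to the restriction of the blueprint to $\{r,s,t\}$. Now apply Theorem~\ref{thm:RT}.
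\end{proof}

\subsection{The embeddings}

Let $\Xi$ be a labelled building conforming to the blueprint of Proposition~\ref{prop:blueprint}, with base chamber~$o$. Its panels have cardinality $\kappa$, so it is thick. Given a reduced word $s_1\cdots s_k$ and labels $a_j\in A_{s_j}$, there is a unique gallery in $\Xi$ starting at $o$ with this type and these labels.

Let $i\in\{1,2\}$ and $y\in\Delta_i$. Each reduced expression for $\delta(c,y)$ is the type of a unique gallery from $c$ to $y$ in~$\Delta_i$. Let $f_i(y)$ be the end of the gallery from $o$ in $\Xi$ having the same type and the same labels.

We check that $f_i(y)$ does not depend on the reduced expression. Any two reduced expressions are connected by braid moves, so consider two which differ by one braid move of type $\{s,t\}$. The corresponding galleries in $\Delta_i$ agree except in a residue $R$ of type $\{s,t\}$, where they contain the two minimal galleries from the gate of $R$ to one chamber of $R$ opposite it. By Proposition~\ref{prop:blueprint}(a), the two corresponding sequences of labels lead from the base chamber of $\Pi_{st}$ to a common chamber. In $\Xi$ the common initial segment of the two galleries ends at the gate of a residue of type $\{s,t\}$, since its type stays reduced when either $s$ or $t$ is appended. As $\Xi$ conforms to the blueprint, the two galleries meet again after crossing this residue. From there on they agree.

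Thus $f_i$ is well defined. By construction it sends each $s$-step to an $s$-step with the same label. By Lemma~\ref{lem:labels} it therefore maps each $s$-panel injectively into an $s$-panel, and so it is an embedding by Lemma~\ref{lem:local}. Finally, if $y\in\Delta_0$ then the galleries used to define $f_1(y)$ and $f_2(y)$ lie in~$\Delta_0$, and their labels were defined in~$X$. Hence $f_1(y)=f_2(y)$, and Theorem~\ref{thm:main}(a) is proved.\qed

\section{Strong transitivity and applications}\label{sec:3}

The passage from amalgamation to homogeneity is the classical argument of Fra\"{\i}ss\'e and J\'onsson~\cite{Jon:60}. We include the short proof. A \textit{partial automorphism} of a building means an isomorphism between two of its subbuildings.

\begin{lemma}\label{lem:extend}
Let $\Delta$ be a building of flexible type. There is a thick building $\Delta^+\supseteq\Delta$ such that every partial automorphism of $\Delta$ extends to a partial automorphism of $\Delta^+$ whose domain and image contain~$\Delta$.
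\end{lemma}

\begin{proof}
Let $f:Y\to Y'$ be a partial automorphism of a building $\Delta'$ of the given type. Apply Theorem~\ref{thm:main}(a) to two copies of $\Delta'$, with $Y$ embedded in the first by $f$ and in the second by inclusion. We obtain embeddings $j_1,j_2:\Delta'\to\Xi$ with $j_1\circ f=j_2|_Y$. Identifying $\Delta'$ with $j_1(\Delta')$, we see that $j_2$ is a partial automorphism of $\Xi$ which extends $f$ and has domain~$\Delta'$. Applying the same argument to $j_2^{-1}$, we may also arrange that the image contains~$\Delta'$.

Now well-order the partial automorphisms of $\Delta$ and treat them in turn, enlarging the building at each stage and taking unions at limit ordinals.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}$(b)$]
Starting from the given building $\Delta^{(0)}$, define $\Delta^{(\alpha+1)}=(\Delta^{(\alpha)})^+$, and take unions at limit ordinals. Let $\Delta^*=\Delta^{(\omega_1)}$. This is a thick building. An isomorphism $f$ between countable subbuildings of $\Delta^*$ is a partial automorphism of $\Delta^{(\alpha)}$ for some $\alpha<\omega_1$. By Lemma~\ref{lem:extend} there is an increasing chain of partial automorphisms $f_{\beta}$ of $\Delta^{(\beta)}$, for $\alpha\leq\beta<\omega_1$, such that $f_{\alpha}=f$ and the domain and image of $f_{\beta+1}$ contain $\Delta^{(\beta)}$. The union of this chain is an automorphism of $\Delta^*$ extending~$f$.

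Apartments are countable subbuildings, and any two apartments with a distinguished chamber are isomorphic. Strong transitivity follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}$(c)$]
Apply (b) to the thin building of type $(W,S)$. Fix an apartment $\Sigma$ of $\Delta^*$ and a chamber $c\in\Sigma$. Choose a countable subgroup $G_0\leq\Aut(\Delta^*)$ such that the stabiliser of $\Sigma$ in $G_0$ is transitive on $\Sigma$, and such that for each $s\in S$ some element of $G_0$ fixes $c$ and moves the $s$-neighbour of $c$ in~$\Sigma$. This is possible by thickness and strong transitivity. Given $G_k$, choose a countable group $G_{k+1}$ with $G_k\leq G_{k+1}\leq\Aut(\Delta^*)$ such that any two chambers of $G_k\Sigma$ lie in $g\Sigma$ for some $g\in G_{k+1}$.

Let $G=\bigcup_k G_k$ and $\Delta=G\Sigma$. Any two chambers of $\Delta$ lie in an apartment $g\Sigma\subseteq\Delta$, and so $\Delta$ is a subbuilding. By the choice of $G_0$ it is thick, and $G$ is strongly transitive with respect to the apartments $g\Sigma$ with $g\in G$. Hence the stabilisers of $c$ and $\Sigma$ form a BN-pair of type $(W,S)$ in~$G$, see \cite[\S6.2]{AB:08}.
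\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A subdiagram of type $\sH_3$ is excluded by~\cite{Tit:77}. Apart from the types $\sA_3$, $\sB_3$ and $\sH_3$, every system of rank at most $3$ is flexible. The first two of these types are crystallographic, and (a) follows. Each of the three types is spherical and has both a $2$ and a $3$ in its Coxeter matrix, so the systems in (b) are flexible.

For (c) we may assume that $|S|\geq 4$. Then every edge of the diagram lies in a proper connected subdiagram of rank~$3$. The only non-crystallographic connected spherical or affine diagram of rank $3$ is~$\sH_3$. So if there is no subdiagram of this type, then $(W,S)$ is crystallographic and \cite{MT:72} applies.
\end{proof}

\begin{remark}\label{rem:limit}
Theorem~\ref{thm:main}(a) fails in type $\sA_3$, because the projective spaces of dimension $3$ over $\mathbb{F}_2$ and $\mathbb{F}_3$ do not embed in a common building of this type. So an extension of our argument to the remaining diagrams would have to work in a restricted class of buildings. We do not know whether every Coxeter system with no subdiagram of type $\sH_3$ is a Weyl system.
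\end{remark}

\section{Split BN-pairs of rank $2$}\label{sec:4}

In this section we prove Theorem~\ref{thm:split}. The previous construction gives no control over the pointwise stabiliser of an apartment. We therefore build the group and the polygon together, in the spirit of~\cite{Tit:77} and of the construction of sharply $2$-transitive groups in~\cite{RST:17}.

Fix $n\geq 3$, a cycle $\Sigma$ of length $2n$, and an edge $c$ of~$\Sigma$. Let $N$ be a free group of rank $2$, acting on $\Sigma$ through an epimorphism onto the dihedral group of the $2n$ type-preserving automorphisms of~$\Sigma$. Let $H$ be the kernel of this action. Note that in an $n$-sparse graph a path of length $n+1$ lies in at most one cycle of length~$2n$.

\begin{defn}
Let $G\geq N$ be a countable torsion-free group acting, with types preserved, on a countable $n$-sparse graph $\Gamma\supseteq\Sigma$, and suppose that this action extends that of $N$ on~$\Sigma$. The pair $(G,\Gamma)$ is \textit{admissible} if:
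\begin{enumerate}
\item[(A1)] the setwise stabiliser of $\Sigma$ is $N$, and no nontrivial element of $H$ fixes a vertex outside~$\Sigma$;
\item[(A2)] if $g\in G$ is nontrivial, then any two vertices fixed by $g$ are at distance at most $n$, and any path of length $n+1$ fixed pointwise by $g$ lies in a $G$-translate of~$\Sigma$.
\end{enumerate}
An \textit{extension} of $(G,\Gamma)$ is an admissible pair $(G',\Gamma')$ with $G\leq G'$ and $\Gamma\subseteq\Gamma'$, compatibly with the actions, such that the stabiliser $G_c$ is a free factor of~$G'_c$.
\end{defn}

\begin{lemma}\label{lem:join}
Let $(G,\Gamma)$ be admissible, and let $x,y$ be $n$-distant vertices of~$\Gamma$. There is an extension in which $x$ and $y$ are joined by a path of length~$n-1$.
\end{lemma}

\begin{proof}
If $g\in G$ stabilises $\{x,y\}$, then $g^2=1$ by (A2), and so $g=1$. Join each pair in the $G$-orbit of $\{x,y\}$ by a new path of length $n-1$. The resulting graph $\Gamma'$ is $n$-sparse by Lemma~\ref{lem:graphs}(b). The group $G$ acts freely on the new vertices, and distances between old vertices do not increase. Hence $(G,\Gamma')$ is an extension.
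\end{proof}

\begin{lemma}\label{lem:glue}
Let $(G,\Gamma)$ be admissible, and let $\Sigma'$ be a cycle of length $2n$ in~$\Gamma$. There is an extension $(G',\Gamma')$ in which $\Sigma'$ is a $G'$-translate of~$\Sigma$.
\end{lemma}

\begin{proof}
We may assume that $\Sigma'$ is not a $G$-translate of~$\Sigma$. By (A2) its pointwise stabiliser is trivial. Its setwise stabiliser is therefore finite, and hence trivial.

Choose a type-preserving isomorphism $\iota:\Sigma\to\Sigma'$, and let $G'=G*\langle\tau\rangle$ with $\tau$ of infinite order. The induced graph $G'\times_G\Gamma$ is a disjoint union of copies of $\Gamma$ indexed by~$G'/G$. Let $\Gamma'$ be its quotient under the identifications
$$
[g\tau,x]=[g,\iota(x)]\qquad\text{for $g\in G'$ and $x$ a vertex or an edge of $\Sigma$}.
$$
Then $G'$ acts on $\Gamma'$ and $\tau\Sigma=\Sigma'$.

Let $\mathcal{T}$ be the Bass--Serre tree~\cite{Ser:80} with vertex set $G'/G$ and with one edge joining $gG$ to $g\tau G$ for each $g\in G'$. Its edge stabilisers are trivial. Two copies of $\Gamma$ which are adjacent in $\mathcal{T}$ are glued along a translate of~$\Sigma$. Since $\mathcal{T}$ is a tree, each copy embeds in~$\Gamma'$. Moreover, for each vertex or edge $x$ of $\Gamma'$, the copies containing $x$ form a subtree $\mathcal{T}_x$, and $x$ lies in the gluing cycle of every edge of~$\mathcal{T}_x$. By Lemma~\ref{lem:graphs}(a) and induction over finite subtrees of $\mathcal{T}$, the graph $\Gamma'$ is $n$-sparse.

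We verify (A1). Consider the subtree formed by the copies which contain~$\Sigma$. Its edges at the vertex $G$ lead to the vertices $g\tau^{-1}G$ with $g\in N$. In each of these neighbouring copies the cycle $\Sigma$ plays the role of~$\Sigma'$. As $\Sigma'$ has trivial stabiliser in $G$ and is not a $G$-translate of $\Sigma$, it is the gluing cycle of only one edge of $\mathcal{T}$ at that copy. So the subtree is an infinite star with centre~$G$. An element of $G'$ stabilising $\Sigma$ fixes this centre, so it lies in $G$, and hence in~$N$.

Next let $1\neq g\in G'$. Any two $g$-invariant subtrees of $\mathcal{T}$ meet, for otherwise $g$ would fix an edge on the path between them. In particular, if $g\in H$ fixes a vertex $x$ of $\Gamma'$, then $\mathcal{T}_x$ contains the vertex~$G$. Thus $x\in\Gamma$, and so $x\in\Sigma$. This proves~(A1).

For (A2), let $Y$ be either a pair of vertices fixed by $g$, or the set of edges of a path of length $n+1$ fixed pointwise by~$g$. The finitely many subtrees $\mathcal{T}_x$ with $x\in Y$ are $g$-invariant, so they meet pairwise. Hence their intersection $\mathcal{T}_Y$ is nonempty. If $\mathcal{T}_Y$ contains an edge, then $Y$ lies in a translate of $\Sigma$, and the required conclusion holds. Otherwise $\mathcal{T}_Y$ consists of a single copy of $\Gamma$, which is stabilised by~$g$. The conclusion then follows from (A2) for $(G,\Gamma)$ after conjugation.

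Finally, $G'_c$ acts on the tree $\mathcal{T}_c$ without inversions and with trivial edge stabilisers, and the stabiliser of the vertex $G$ is~$G_c$. Hence $G_c$ is a free factor of~$G'_c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $\Lambda$ be a countable thick generalised $n$-gon. Let $G_0=N$, and let $\Gamma_0$ be the disjoint union of $\Sigma$ and $N\times\Lambda$, with $N$ permuting the copies of $\Lambda$ freely. The pair $(G_0,\Gamma_0)$ is admissible, and the stabiliser of $c$ in $G_0$ is~$H$.

Using Lemmas~\ref{lem:join} and~\ref{lem:glue} and a diagonal enumeration, we obtain a sequence of extensions $(G_k,\Gamma_k)$ whose union $(G,\Gamma)$ has two properties. Firstly, $\Gamma$ has no $n$-distant pair of vertices. Secondly, every cycle of length $2n$ in $\Gamma$ is a $G$-translate of~$\Sigma$.

The graph $\Gamma$ is $n$-sparse and all of its valencies are at least~$2$. By the first property its diameter is at most $n$, and so it is a generalised $n$-gon. By the second property, and since $N$ is transitive on the edges of $\Sigma$, the group $G$ is strongly transitive. As $\Gamma$ contains $\Lambda$, it follows that $\Gamma$ is thick. Condition (A1) passes to the union. Therefore $G$ acts faithfully, and the pointwise stabiliser of $\Sigma$ is~$H$.

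Let $B_k$ be the stabiliser of $c$ in $G_k$, so that $B_0=H$ and $B=G_c=\bigcup_kB_k$. Since $B_k$ is a free factor of $B_{k+1}$, the identity map of $H$ extends successively to homomorphisms $B_k\to H$. Their union is a retraction $B\to H$. If $U$ is its kernel, then $B=U\rtimes H$. The group $B$ is transitive on the chambers opposite $c$, and $H$ is the stabiliser of one of them. Hence $U$ acts regularly on these chambers.

A thick subpolygon of a Moufang polygon is Moufang, see \cite[\S5.2]{HVM:98}. So if $\Lambda$ is chosen to be non-Moufang, for example a free generalised $n$-gon, then $\Gamma$ is not Moufang.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB:08}
P.~Abramenko and K.~S. Brown.
\newblock {\em Buildings: Theory and Applications}.
\newblock Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem{BK:12}
A.~Berenstein and M.~Kapovich.
\newblock Affine buildings for dihedral groups.
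\newblock {\em Geom. Dedicata}, 156:171--207, 2012.

\bibitem{FS:73}
P.~Fong and G.~M. Seitz.
\newblock Groups with a $(B,N)$-pair of rank $2$, I and II.
\newblock {\em Invent. Math.}, 21:1--57, 1973, and 24:191--239, 1974.

\bibitem{Hee:90}
J.-Y. H\'ee.
\newblock Construction de groupes tordus en th\'eorie de Kac--Moody.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 310:77--80, 1990.

\bibitem{Jon:60}
B.~J\'onsson.
\newblock Homogeneous universal relational systems.
\newblock {\em Math. Scand.}, 8:137--142, 1960.

\bibitem{MT:72}
R.~V. Moody and K.~L. Teo.
\newblock Tits' systems with crystallographic Weyl groups.
\newblock {\em J. Algebra}, 21:178--190, 1972.

\bibitem{RST:17}
E.~Rips, Y.~Segev, and K.~Tent.
\newblock A sharply $2$-transitive group without a non-trivial abelian normal subgroup.
\newblock {\em J. Eur. Math. Soc.}, 19:2895--2910, 2017.

\bibitem{Ron:86}
M.~A. Ronan.
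\newblock A construction of buildings with no rank $3$ residues of spherical type.
\newblock In {\em Buildings and the Geometry of Diagrams (Como, 1984)}, Lecture Notes in Mathematics 1181, pages 242--248. Springer, 1986.

\bibitem{Ron:89}
M.~A. Ronan.
\newblock {\em Lectures on Buildings}.
\newblock Academic Press, 1989.

\bibitem{RT:87}
M.~A. Ronan and J.~Tits.
\newblock Building buildings.
\newblock {\em Math. Ann.}, 278:291--306, 1987.

\bibitem{Ser:80}
J.-P. Serre.
\newblock {\em Trees}.
\newblock Springer, 1980.

\bibitem{Str:15}
K.~Struyve.
\newblock Free constructions of geometries of Coxeter type.
\newblock arXiv:1505.05475, 2015.

\bibitem{Ten:00}
K.~Tent.
\newblock Very homogeneous generalized $n$-gons of finite Morley rank.
\newblock {\em J. London Math. Soc. (2)}, 62:1--15, 2000.

\bibitem{Ten:04}
K.~Tent.
\newblock Split BN-pairs of rank $2$: the octagons.
\newblock {\em Adv. Math.}, 181:308--320, 2004.

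\bibitem{Ten:11}
K.~Tent.
\newblock On polygons, twin trees and CAT(1)-spaces.
\newblock {\em Pure Appl. Math. Q.}, 7(3):1023--1038, 2011.

\bibitem{TVM:03}
K.~Tent and H.~Van Maldeghem.
\newblock Moufang polygons and irreducible spherical BN-pairs of rank $2$, I.
\newblock {\em Adv. Math.}, 174:254--265, 2003.

\bibitem{Tit:77}
J.~Tits.
\newblock Endliche Spiegelungsgruppen, die als Weylgruppen auftreten.
\newblock {\em Invent. Math.}, 43:283--295, 1977.

\bibitem{TW:02}
J.~Tits and R.~M. Weiss.
\newblock {\em Moufang Polygons}.
\newblock Springer Monographs in Mathematics, Springer, 2002.

\bibitem{HVM:98}
H.~Van Maldeghem.
\newblock {\em Generalized Polygons}.
\newblock Monographs in Mathematics 93, Birkh\"auser, 1998.

\end{thebibliography}
\end{document}
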